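\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bb}{\mathfrak{b}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\nn}{\mathfrak{n}}

\begin{document}

\title{Stably free modules which no 2-complex realises}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\vspace{-9mm}
\begin{abstract}
We construct a finite 2-complex with torsion-free fundamental group and free second homotopy module, together with a finite $D(2)$ complex of the same fundamental group and Euler characteristic, whose stably free second homotopy module is not that of any 2-complex. For this group, Wall's $D(2)$ problem has a negative answer in every Euler characteristic that occurs.
\end{abstract}

\bigskip
{\tiny\noindent {\bf MSC classes} Primary: 57K20, 57M05. Secondary: 55P15, 20C07, 20F06, 16S34

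}

\section{Introduction}

If the second homotopy module $H_2(\widetilde{Y})$ of a finite 2-complex $Y$ is free over $\Z[\pi_1(Y)]$, then it remains free when we add bubbles to $Y$, that is, wedge on 2-spheres. Schanuel's lemma says that any other finite 2-complex with the same fundamental group has a stably free second homotopy module. One may then ask which stably free modules arise in this way.

Some non-free ones do. For the trefoil group this goes back to Dunwoody and Berridge \cite{Berr,Dunw}, and was developed by Harlander and Jensen \cite{Jens}. See \cite{Nich,Thom} for later work. For the Klein bottle group, Harlander and Misseldine \cite{Harl} realised non-free stably free modules by finite $D(2)$ complexes. Here a $D(2)$ complex is a connected complex $X$ of dimension at most 3, with $H_3(\widetilde{X})=0$ and with vanishing third cohomology for all local coefficients.

Wall's $D(2)$ problem \cite{Wall} asks whether every finite $D(2)$ complex has the homotopy type of a finite 2-complex. As Mannan explains in \cite{Mann}, the hope was to answer it by showing that no 2-complex has one of these modules. He found instead that a non-free module is realised, by his fake Klein bottle with bubble. We show that the strategy succeeds for a different torsion-free group, with any number of bubbles:

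\bigskip
\noindent{\bf Theorem A.} There is a torsion-free group $G$ of cohomological dimension 3 and an integer $m$, such that every finite $D(2)$ complex with fundamental group $G$ has Euler characteristic at least $m$, and such that the following hold for each $k\geq m$.
\begin{enumerate}
\item[(i)] There is a finite 2-complex $Y_k$ with $\pi_1(Y_k)=G$, $\chi(Y_k)=k$ and $H_2(\widetilde{Y_k})\cong\Z[G]^k$.
\item[(ii)] There is a finite $D(2)$ complex $X_k$ with $X_k\vee S^2\simeq Y_k\vee S^2$. Thus $\pi_1(X_k)=G$, $\chi(X_k)=k$, and $P_k=H_2(\widetilde{X_k})$ satisfies $P_k\oplus\Z[G]\cong\Z[G]^{k+1}$.
\item[(iii)] No 2-complex $T$, finite or infinite, has $\pi_1(T)\cong G$ and $H_2(\widetilde{T})\cong P_k$, under any identification of $\pi_1(T)$ with $G$. In particular $X_k$ is not homotopy equivalent to a 2-complex.
\end{enumerate}

\bigskip
The first negative answer to Wall's problem was given recently by OpenAI \cite{Open}. Smaller examples followed, due to Bartholdi, Bridson, Mikhailov and Nicholson \cite{BBMN} and to Ivanov \cite{Ivan}. The fundamental groups of all these examples have torsion. Moreover, in \cite{Open} and \cite{BBMN} the $D(2)$ complex has smaller Euler characteristic than every finite 2-complex with its fundamental group, so what fails is that the group needs too many relators.

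That cannot happen for our group $G$, as $Y_m$ already attains the least possible Euler characteristic. The complexes $X_k$ are counterexamples of the other kind that has been sought, coming from failure of cancellation. By (ii), they have the same Betti numbers as the $Y_k$ for every finite-dimensional local system. To our knowledge, no counterexample of this kind has been published, and no stably free module which is realised by a finite $D(2)$ complex has been shown to be unrealisable by 2-complexes.

The group $G$ is the fundamental group of a circle bundle over an aspherical 2-complex, and $Y_m$ is the 2-skeleton of this bundle. The base is a variant of the Rips construction \cite{Rips}. The group acts on an infinite-dimensional vector space $M$ over $\F_7$, built from a tree. Sending each vertex to the edge which leaves it towards a fixed end gives an isomorphism $M\cong M^2$, in the manner of Leavitt's rings \cite{Leav} and the paradoxical actions of Ara and Exel \cite{Ara}. The main algebraic step is to lift this paradox to the integral group ring, obtaining a stably free module with $P_k\otimes M=0$. We then apply the tower argument of \cite{Open} on an infinite cover.

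We do not settle the $D(2)$ problem for the Klein bottle group itself. At the end of the paper we explain why our argument cannot apply to a group which has an aspherical 2-complex.

\section{Presentation of the group $G$}\label{pressec}

We begin with a quotient $\Gamma$ of the group we want. Let $\Lambda=\mathrm{SL}_2(\F_7)$. This is a perfect group of order 336, generated by the following elements of order 7:
\[
u=\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad v=\begin{pmatrix}1&0\\1&1\end{pmatrix}.
\]
Let $\zeta=-I\in\Lambda$, and let $W=\F_7^2$ be the natural $\Lambda$-module. Define $\Gamma$ to be the quotient of $\Lambda\times\langle c,d,x,y\,\vert\,c^2,d^2\rangle$ by the single relation
\begin{equation}\label{parity}
(cxcx^{-1})(dydy^{-1})=\zeta.
\end{equation}
The group $\Gamma$ is finitely presented, and $\zeta$ is central in it. Killing $\Lambda,c,d$ gives a homomorphism from $\Gamma$ onto the free group $F$ on $x,y$.

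Consider the tree with vertex set $F$, with $x$-edges $\{g,xg\}$ and $y$-edges $\{g,yg\}$. Choose an end of this tree and direct every edge towards it. Then exactly one edge leaves each vertex, and this is a bijection from vertices to edges. Let
\[
M=W\otimes_{\F_7}\F_7[F]=\bigoplus_{g\in F}W\otimes g.
\]
We let $\Lambda$ act on the first factor, and $x,y$ act on the second factor by left multiplication. We let $c$ act on $W\otimes g$ as $-1$ if the edge $\{g,xg\}$ leaves $g$, and as $+1$ otherwise. We define the action of $d$ in the same way, using the edge $\{g,yg\}$.

\begin{lemma}\label{module}
These actions make $M$ a left $\Gamma$-module.
\end{lemma}

\begin{proof}
Only (\ref{parity}) needs checking. The element $xcx^{-1}$ acts on $W\otimes g$ as $+1$ if the edge $\{x^{-1}g,g\}$ leaves $g$, and as $-1$ otherwise. Hence $cxcx^{-1}$ acts on $W\otimes g$ as $+1$ if the edge leaving $g$ is an $x$-edge, and as $-1$ if it is a $y$-edge. For $dydy^{-1}$ the signs are reversed. So the product always acts as $-1$, as does $\zeta$.
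\end{proof}

As $\Lambda$ acts faithfully on $M$, we may regard it as a normal subgroup of $\Gamma$.

Let $\phi$ be the homomorphism from the free group on $a,b,x,y$ to $\Gamma$, mapping
\[
a\mapsto uc,\qquad b\mapsto vd,\qquad x\mapsto x,\qquad y\mapsto y.
\]
It sends $a^7,a^8,b^7,b^8$ to $c,u,d,v$, so it is surjective. It kills $a^{14}$ and $b^{14}$. Choose reduced words $w_1,\dots,w_m$ such that $\phi(w_1)=\zeta$, and such that the list $w_2,\dots,w_m$ normally generates $\ker\phi$ and includes the words
\begin{equation}\label{conjugates}
ga^{14}g^{-1},\quad gb^{14}g^{-1},\qquad g\in\{1,a^{\pm1},b^{\pm1},x^{\pm1},y^{\pm1}\}.
\end{equation}
By adding copies of the empty word to the list, we arrange that $m\geq 338^2$. We make no attempt to keep $m$ small. For a positive integer $n$, put
\[
h_j=\prod_{i=jn+1}^{jn+n}a^{14i}b^{14i}a^{-14i}b^{-14i},\qquad r_j=w_jh_j\qquad(1\leq j\leq m),
\]
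with the factors in increasing order of $i$. Let $K$ be the presentation complex of $\langle a,b,x,y\,\vert\,r_1,\dots,r_m\rangle$.

\begin{lemma}\label{aspherical}
For $n$ sufficiently large, $K$ is aspherical.
\end{lemma}

\begin{proof}
The complex of a $C'(1/6)$ presentation is aspherical, provided that no relator is a proper power, or conjugate to another relator or its inverse (see \cite[Chapter V]{Lynd} and \cite{Chis}). Regard the $r_j^{\pm1}$ as cyclically reduced cyclic words. It suffices to show that any word with two different occurrences in these cyclic words is shorter than one sixth of each of them.

Let $\ell$ be the greatest length of a $w_j$, and take $n>\ell+4$. A \emph{syllable} of a word is a maximal subword which is a power of one generator. All syllables of $h_j$ are longer than $\ell$, so all but the first and last of them survive as syllables of $r_j$. Call these, and the corresponding syllables of $r_j^{-1}$, \emph{intact}. Each $r_j^{\pm1}$ has at most $\ell+2$ other syllables.

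Writing $p=14i$, two consecutive intact syllables have one of the forms
\[
\begin{array}{llll}
a^pb^p,& b^pa^{-p},& a^{-p}b^{-p},& b^{-p}a^{p+14},\\[2pt]
b^{-p}a^{-p},& a^pb^{-p},& b^pa^p,& a^{-p-14}b^p.
\end{array}
\]
The first letter and the two signs distinguish these eight forms, and $p$ determines $i$ and $j$. So such a pair occurs only once as a pair of intact syllables.

Consider two occurrences of a word with $4\ell+12$ syllables. Its inner syllables can be divided into $2\ell+5$ consecutive pairs. At most $2\ell+4$ inner syllables fail to be intact in one occurrence or the other. Thus some pair is intact in both, and the occurrences coincide.

Hence a word with two different occurrences has at most $4\ell+11$ syllables, each of length at most $14(m+1)n+\ell$. Its length is bounded linearly in $n$, whereas each $r_j$ has length at least $56n^2-\ell$.
\end{proof}

Fix such an $n$. We define $G$ by the presentation
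\[
\mathcal{P}=\langle a,b,x,y,z\,\vert\,[a,z],\,[b,z],\,[x,z],\,[y,z],\,\,r_1z^{-1},\,r_2,\dots,r_m\rangle,
\]
and we let $Y$ be its presentation complex. Thus $\chi(Y)=1-5+(m+4)=m$. Write $S=\Z[G]$. Chain groups of universal covers are right $S$-modules. Let $D_1,\dots,D_m\in C_2(\widetilde{Y})$ be the basis elements indexed by $r_1z^{-1},r_2,\dots,r_m$. We call the other four 2-cells the \emph{torus cells}.

\begin{lemma}\label{free}
The group $G$ is torsion-free, of cohomological dimension 3. The module $H_2(\widetilde{Y})$ is freely generated by elements $\tau_1,\dots,\tau_m$ of the form
\[
\tau_j=D_j(z-1)+(\text{an $S$-linear combination of torus cells}).
\]
Every finite $D(2)$ complex with fundamental group $G$ has Euler characteristic at least $m$.
\end{lemma}

\begin{proof}
We build a circle bundle $E$ over $K$. Start with $K^{(1)}\times S^1$, where the circle factor is the edge $z$. Its 2-cells are the torus cells. For each $j$ attach a copy of $D^2\times S^1$ along the map
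\[
\partial D^2\times S^1\to K^{(1)}\times S^1,\qquad (p,\theta)\mapsto(r_j(p),\gamma_j(p)\theta).
\]
Here $\gamma_j=1$ for $j\geq2$. The map $\gamma_1\colon\partial D^2\to S^1$ has degree $-1$, and equals 1 outside an arc on which the loop $r_1$ pauses at the base point. The copy of $D^2\times S^1$ contributes the 2-cell $D^2\times\{1\}$ and one 3-cell, so the 2-skeleton of $E$ is $Y$.

By lemma \ref{aspherical}, the finite 3-complex $E$ is aspherical. So $G$ is torsion-free, and the boundary map $C_3(\widetilde{E})\to H_2(\widetilde{Y})$ is an isomorphism. A lift of the $j$th 3-cell is a cylinder $D^2\times[0,1]$. Its two ends are lifts of the same 2-cell, differing by $z$, and its side lies over $K^{(1)}\times S^1$. For a suitable lift and orientation, its boundary $\tau_j$ has the stated form.

Killing $\Lambda$ and abelianising modulo 2 maps $\Gamma$ onto $(\Z/2)^4$, and takes $\phi(a),\phi(b),\phi(x),\phi(y)$ to a basis. As $\phi(r_j)\in\Lambda$, every generator has even exponent sum in $r_j$. Up to sign, these exponent sums are the coefficients of the torus cells in the image of $\tau_j$ in $C_2(Y;\Z)$, and the other coefficients are zero. So the third boundary map of $E$ vanishes with coefficients in $\F_2$. Thus $H_3(G;\F_2)\neq0$, which gives the cohomological dimension, and $H_2(Y;\F_2)\cong H_2(G;\F_2)$.

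Finally let $X$ be a finite $D(2)$ complex with fundamental group $G$. Then $H_3(X;\F_2)=0$, and $H_2(X;\F_2)$ maps onto $H_2(G;\F_2)$. Hence
\[
\chi(X)\geq1-\dim H_1(G;\F_2)+\dim H_2(G;\F_2)=\chi(Y)=m.\qedhere
\]
\end{proof}

Let $N\subset G$ be the subgroup generated by $a^{14}$ and $b^{14}$.

\begin{lemma}\label{kernel}
The subgroup $N$ is perfect and normal, and $\phi$ induces an isomorphism $G/N\cong\Gamma$ taking $z$ to $\zeta$.
\end{lemma}

\begin{proof}
The elements $a,b,x,y$ generate $G$, since $z=r_1$. For $j\geq2$ we have $w_j=h_j^{-1}\in[N,N]$ in $G$. Applied to the words (\ref{conjugates}), this shows that $N$ is perfect and normal. Extending $\phi$ by $z\mapsto\zeta$ kills the relators of $\mathcal{P}$ and kills $N$, so it gives a homomorphism $G/N\to\Gamma$. This has an inverse, because $w_2,\dots,w_m$ are trivial in $G/N$ and normally generate $\ker\phi$.
\end{proof}

From now on we regard $M$ as a left $S$-module. The central element $z$ acts on it as $-1$.

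\section{Construction of the complexes $X_k$}

The action of $\Lambda$ on $W$ gives a surjective ring homomorphism $\Z[\Lambda]\to M_2(\F_7)$. Let $\cc$ be its kernel. As an abelian group, $\cc$ is free of rank 336. The next lemma expresses the familiar rigidity of $W$, which has no self-extensions and does not lift to $\Z/49$. We give a direct proof.

\begin{lemma}\label{rigid}
We have $\cc^2=\cc$.
\end{lemma}

\begin{proof}
We work in $R=\Z[\Lambda]/\cc^2$. This is an algebra over $\Z/49$, and the ideal $J=\cc/\cc^2$ satisfies $J^2=0$. As $R/J$ has $7^4$ elements, it suffices to show that $R$ has at most $7^4$ elements.

Let $\omega=31\in\Z/49$, so that $\omega^6=1$ and $\omega\equiv3$ modulo 7. The six powers of $\omega$ differ pairwise by units. The element $t=\mathrm{diag}(3,5)\in\Lambda$ has order 6, so $1\in R$ is a sum of six orthogonal idempotents, on which $t$ acts by these powers. In $R/J$ only the eigenvalues $\omega^{\pm1}$ occur. The other four idempotents lie in $J$, and so are zero. Thus there are orthogonal idempotents $e,f$ with
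\[
1=e+f,\qquad t=\omega e+\omega^{-1}f.
\]

Let $\nu=u-1$. Then $\nu^2\in J$, so $\nu^4=0$. The usual identities for the logarithm and exponential hold in $\Z[\frac16][\nu]/(\nu^4)$, and so apply to
\[
\xi=\log u=\nu-\nu^2/2+\nu^3/3\in R.
\]
From $u^7=1$ we get $7\xi=0$. From $tut^{-1}=u^2$ we get $t\xi t^{-1}=2\xi=\omega^2\xi$. Conjugation by $t$ multiplies $eRe,fRf,eRf,fRe$ by $1,1,\omega^2,\omega^{-2}$ respectively, so $\xi\in eRf$. Hence $\xi^2=0$ and $u=\exp\xi=1+\xi$. In the same way $tvt^{-1}=v^4$ gives $v=1+\eta$, with $\eta\in fRe$ and $7\eta=0$.

The element $\rho=uv^{-1}u=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ of $\Lambda$ satisfies $t\rho t=\rho$. This forces $e\rho e=f\rho f=0$. On the other hand, multiplying out $\rho=(1+\xi)(1-\eta)(1+\xi)$ gives
\[
e\rho e=e-\xi\eta,\qquad f\rho f=f-\eta\xi.
\]
So $\xi\eta=e$ and $\eta\xi=f$. The additive span of $e,f,\xi,\eta$ is therefore a subring killed by 7. It contains $u$ and $v$, so it is all of $R$.
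\end{proof}

Since $c,d,x,y$ commute with $\Lambda$, we have a two-sided ideal $\cc\,\Z[\Gamma]=\Z[\Gamma]\,\cc$ of $\Z[\Gamma]$. Let $\bb\lhd S$ be its preimage. Note that $\bb M=0$, and that $7$ and $1+z$ lie in $\bb$.

\begin{lemma}\label{idempotent}
There are elements $g_1,\dots,g_{338}\in\bb$ such that
\[
\bb=\sum_l Sg_l=\sum_l g_l\,\bb.
\]
\end{lemma}

\begin{proof}
Let $\nn$ be the kernel of $S\to\Z[\Gamma]$. By lemma \ref{kernel}, the elements $a^{14}-1$ and $b^{14}-1$ generate $\nn$ both as a left ideal and as a right ideal. Take these two elements, together with lifts to $S$ of a $\Z$-basis of $\cc$. The resulting elements $g_1,\dots,g_{338}$ generate $\bb$ on either side.

For $g,h\in N$ we have
\[
ghg^{-1}h^{-1}-1=\big((g-1)(h-1)-(h-1)(g-1)\big)g^{-1}h^{-1}\in\nn^2.
\]
As $N$ is perfect, it follows that $\nn=\nn^2\subset\bb^2$. By lemma \ref{rigid}, the ideals $\bb^2$ and $\bb$ have the same image in $\Z[\Gamma]$. Hence $\bb=\bb^2=\sum_lg_lS\bb=\sum_lg_l\bb$.
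\end{proof}

We now express the bijection between vertices and edges of the tree by elements of $S$.

\begin{lemma}\label{paradox}
For each $k\geq1$ there are $B_0,\dots,B_k\in S$ such that $\bb+\sum_iSB_i=S$, and such that the map
\[
M\to M^{k+1},\qquad\mu\mapsto(B_0\mu,\dots,B_k\mu)
\]
is bijective.
\end{lemma}

\begin{proof}
Write $c,d$ also for their lifts $a^7,b^7\in G$. For $k=1$ we take
\[
\alpha=(1-c)+(1+c)x^{-1},\qquad\beta=(1-d)+(1+d)y^{-1}.
\]
Let $\mu=w\otimes g\in M$. If the edge leaving $g$ is $\{h,xh\}$, so that $h=g$ or $h=x^{-1}g$, then $(\alpha\mu,\beta\mu)=(2w\otimes h,0)$. If it is $\{h,yh\}$, then $(\alpha\mu,\beta\mu)=(0,2w\otimes h)$. Every edge leaves exactly one vertex, so the map $M\to M^2$ is bijective.

Let $I$ be the left ideal of $S/\bb$ generated by $\alpha$ and $\beta$. In $S/\bb$ the relations of $\Gamma$ hold, $\zeta=-1$, and 2 is invertible. We have
\[
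(1-c)\alpha=2(1-c),\qquad x(1+c)\alpha=2(1+xcx^{-1}).
\]
So in the left module $(S/\bb)/I$, the class of 1 is fixed by $c$ and negated by $xcx^{-1}$. Likewise it is fixed by $d$ and negated by $ydy^{-1}$. It is therefore fixed by the left side of (\ref{parity}), while the right side negates it. So this class is zero, and $I=S/\bb$.

To pass from $k$ to $k+1$, replace the last element $B_k$ by the two elements $\alpha B_k,\beta B_k$. This preserves both properties.
\end{proof}

The $B_i$ are only known to be unimodular modulo $\bb$. We next correct them without changing their action on $M$. This is in the spirit of Gasch\"utz's lemma on lifting generators through a finite normal subgroup \cite{Gasc}, with the equality $\bb^2=\bb$ in place of finiteness.

\begin{lemma}\label{lift}
For each $k\geq338^2$ there are $A_0,\dots,A_k\in S$ such that
\begin{equation}\label{unimodular}
SA_0+\sum_{i=1}^kS(z-1)A_i=S,
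\end{equation}
and such that $\mu\mapsto(A_0\mu,\dots,A_k\mu)$ is a bijection $M\to M^{k+1}$.
\end{lemma}

\begin{proof}
Take $B_0,\dots,B_k$ from lemma \ref{paradox}. We will choose $A_i\equiv B_i$ modulo $\bb$, so the second property will follow from $\bb M=0$. First put
\[
A_0=1+4(1-z)(B_0-1).
\]
Modulo $\bb$ we have $4(1-z)\equiv8\equiv1$, so $A_0\equiv B_0$.

Relabel the indices $1,\dots,338^2$ as pairs $(j,l)$ with $1\leq j,l\leq338$. For each $j$ the element $g_j-\sum_lg_lB_{(j,l)}$ lies in $\bb$. By lemma \ref{idempotent} it equals $\sum_lg_l\,\delta_{jl}$ for some $\delta_{jl}\in\bb$. Put $A_{(j,l)}=B_{(j,l)}+\delta_{jl}$, and put $A_i=B_i$ for $i>338^2$. Then
\[
\sum_lg_lA_{(j,l)}=g_j\qquad(1\leq j\leq338).
\]
So the left ideal $\sum_{i=0}^kSA_i$ contains $\sum_jSg_j=\bb$. It then contains every $B_i$, and so equals $S$.

As $z$ is central, it follows that the left side of (\ref{unimodular}) contains $(z-1)S$. It also contains $A_0$, which lies in $1+(z-1)S$. So it contains 1.
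\end{proof}

For $k\geq m$, let $Y_k$ be the wedge of $Y$ with $k-m$ copies of $S^2$. By lemma \ref{free}, we have $\chi(Y_k)=k$ and $H_2(\widetilde{Y_k})\cong S^k$.

The module $H_2(\widetilde{Y_{k+1}})$ has a basis consisting of $\tau_1,\dots,\tau_m$ and the $k-m+1$ bubbles, which we label $\tau_0,\tau_{m+1},\dots,\tau_k$. With $A_0,\dots,A_k$ as in lemma \ref{lift}, let
\[
\sigma=\sum_{i=0}^k\tau_iA_i\in H_2(\widetilde{Y_{k+1}})=\pi_2(Y_{k+1}).
\]
Define $X_k$ by attaching a single 3-cell to $Y_{k+1}$ along $\sigma$, and let $P_k=H_2(\widetilde{X_k})$.

\begin{lemma}\label{fake}
The complex $X_k$ is a finite $D(2)$ complex, and $X_k\vee S^2\simeq Y_k\vee S^2$. Moreover $P_k\oplus S\cong S^{k+1}$ and $P_k\otimes_SM=0$.
\end{lemma}

\begin{proof}
By lemma \ref{free}, the coefficient of $D_i$ in the cellular chain $\sigma$ is $(z-1)A_i$, for $1\leq i\leq m$. The coefficients of the bubbles are $A_0,A_{m+1},\dots,A_k$. By (\ref{unimodular}) these coefficients generate $S$ as a left ideal. So there is a homomorphism $\lambda\colon C_2(\widetilde{Y_{k+1}})\to S$ with $\lambda(\sigma)=1$. Thus the third boundary map of $\widetilde{X_k}$ is split injective, and $X_k$ is a $D(2)$ complex.

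We have $P_k=H_2(\widetilde{Y_{k+1}})/\sigma S$, and $p\mapsto(p+\sigma S,\lambda(p))$ is an isomorphism $H_2(\widetilde{Y_{k+1}})\to P_k\oplus S$. To realise it by a map, take the inclusion $Y_{k+1}\to X_k\vee S^2$ and alter it on each 2-cell $D$ by the element $[S^2]\lambda(D)$ of $\pi_2(X_k\vee S^2)$. The resulting map is an isomorphism on $\pi_1$ and on the homology of universal covers. By Whitehead's theorem it is a homotopy equivalence.

Finally, $P_k\otimes_SM$ is the cokernel of the map $M\to M^{k+1}$ of lemma \ref{lift}, so it is zero.
\end{proof}

\section{Non-realisability of $H_2(\widetilde{X_k})$}

The next lemma is the tower obstruction of \cite[\S2]{Open}, which uses Howie's towers of infinite cyclic covers \cite{Howi}. There it is stated for finite complexes and rank one complex local systems. The same argument gives the version we need, and we include it.

\begin{lemma}\label{tower}
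Let $T$ be a connected 2-complex, possibly infinite. Let $L$ be a local system on $T$ of non-zero finite-dimensional vector spaces over a field $\F$, with $H_2(T;L)=0$. If $Z$ is a finite connected complex with $H^1(Z;\Z)=0$, then $H_0(Z;f^*L)\neq0$ for every map $f\colon Z\to T$.
\end{lemma}

\begin{proof}
Suppose $H_0(Z;f^*L)=0$. In a 2-complex, second homology is the group of 2-cycles, so its vanishing passes to subcomplexes. We may therefore assume that $T$ is finite. A finite complex is homotopy equivalent to a finite simplicial complex of the same dimension \cite[Theorem 2C.5]{Hatc}. So after simplicial approximation, and after replacing $T$ by the image of $f$, we may assume that $f$ is a simplicial surjection.

Fix this triangulation of $Z$. Consider all triples $(T,L,f)$ with $f$ a simplicial surjection onto a complex of dimension at most 2, with $L$ of finite positive rank, and with $H_2(T;L)=0$ and $H_0(Z;f^*L)=0$. In each, $T$ has at most as many vertices as $Z$. Choose a triple for which $T$ has the most vertices.

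The space $H_0(T;L)$ is a quotient of $H_0(Z;f^*L)$, so it is zero. Hence
\[
\chi(T)\cdot\mathrm{rank}\,L=-\dim H_1(T;L)\leq0.
\]
Thus $T$ has positive first Betti number, and so has a connected infinite cyclic cover $T'$. Write $L$ also for the pulled back local system. The chain groups $C_i(T';L)$ are finitely generated free $\F[t,t^{-1}]$-modules, where $t$ generates the deck group, and reducing modulo $t-1$ gives $C_*(T;L)$. A non-zero 2-cycle on $T'$, divided by the highest possible power of $t-1$, would reduce to a non-zero 2-cycle on $T$. So $H_2(T';L)=0$.

As $H^1(Z;\Z)=0$, the map $f$ lifts to a simplicial map $f'\colon Z\to T'$. Its image $T''$ gives another triple $(T'',L,f')$, and $T''$ maps onto $T$. By maximality, $T''\to T$ is bijective on vertices, so it is an isomorphism. Its inverse is a section of the connected infinite cover $T'\to T$, which is impossible.
\end{proof}

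\begin{thm}\label{notrealised}
For $k\geq m$, there is no connected 2-complex $T$ with an identification $\pi_1(T)=G$ under which $H_2(\widetilde{T})\cong P_k$.
\end{thm}

\begin{proof}
Suppose $T$ is such a complex. Completing $T$ to a $K(G,1)$, by attaching cells of dimension at least 3, gives an exact sequence
\[
H_2(\widetilde{T})\otimes_SM\to H_2(T;M)\to H_2(G;M).
\]
The first term is zero by lemma \ref{fake}. Multiplication on $M$ by a central element of $G$ induces the identity on $H_*(G;M)$ \cite[III.8.1]{Brow}. The central element $z$ acts on $M$ as $-1$, and $M$ has characteristic 7, so the third term is also zero. Hence $H_2(T;M)=0$.

Let $H$ be the kernel of the composite $G\to\Gamma\to F$, and let $T_H$ be the corresponding cover of $T$. The group $G$ permutes the summands $W\otimes g$ of $M$ transitively, and the stabiliser of $L=W\otimes1$ is $H$. So $M\cong S\otimes_{\Z[H]}L$, and
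\[
C_*(\widetilde{T})\otimes_SM\cong C_*(\widetilde{T})\otimes_{\Z[H]}L.
\]
Thus $L$ is a rank 2 local system on $T_H$ with $H_2(T_H;L)=0$.

Let $\Pi\subset H$ be the preimage of $\Lambda$ under $G\to\Gamma$. By lemma \ref{kernel} it is an extension of the finite perfect group $\Lambda$ by the finitely generated perfect group $N$. So $\Pi$ is finitely generated and perfect. Take a finite generating set, and write each generator as a product of commutators of words in the generators. Let $Z$ be the presentation complex with just these generators and relations. Then $Z$ is finite, $H_1(Z;\Z)=0$, and there is a map $f\colon Z\to T_H$ taking $\pi_1(Z)$ onto $\Pi$.

The element $z\in\Pi$ acts on $L$ as $-1$, so the space of coinvariants $H_0(Z;f^*L)$ is zero. This contradicts lemma \ref{tower}.
\end{proof}

\noindent Lemma \ref{free}, lemma \ref{fake} and theorem \ref{notrealised} together prove Theorem A.

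\bigskip
The proof of theorem \ref{notrealised} needed both $H_2(H;L)=0$ and the subgroup $\Pi$. If $G$ had an aspherical 2-complex, then lemma \ref{tower}, applied to a cover of that complex, would make these two requirements incompatible. So the $D(2)$ problem for the Klein bottle group, and for other groups of geometric dimension 2, will need a different argument.

\end{document}
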